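\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\hC}{\hat{\mathbb C}}
\newcommand{\uD}{\mathbb D}
\newcommand{\uH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\bT}{\mathbf T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf The stress-energy tensor of conformal loop ensembles\\ is a local random variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

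\begin{document}
\maketitle

\begin{abstract}
We construct the stress-energy tensor of the nested conformal loop ensemble CLE$_\kappa$ for every $8/3<\kappa<8$, without unproven hypotheses. It is an explicit function of the loops in an arbitrarily small disk, and it has finite moments of all orders. In the plane and in every simply connected domain it satisfies the conformal Ward identities exactly, for any number of insertions, and it transforms with a Schwarzian derivative. Its central charge is $c=(6-\kappa)(3\kappa-8)/(2\kappa)$. It follows that the probability of an event is an infinitely differentiable function of conformal deformations of its support. We also prove that, on the Riemann sphere, the limit of small ellipses proposed by Doyon (2012) exists and gives this field. Doyon's construction was conditional on four hypotheses, was restricted to $\kappa\le4$ and to one insertion, and left the value of the central charge open.
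\end{abstract}

\tableofcontents

\section{Introduction}

In a two-dimensional conformal field theory (CFT), the response of correlation functions to a change of metric is carried by one local field, the stress-energy tensor \cite{BPZ}. Its holomorphic component $T(w)$ is recognized by three properties. Inserting it in a correlation function gives the conformal Ward identities. It transforms as a quadratic differential, up to a Schwarzian derivative. Finally, a product of two insertions has a pole of order four. The last two properties involve the same number, the central charge.

The conformal loop ensembles CLE$_\kappa$, $8/3<\kappa<8$, are the conjectured, and in some cases proved, scaling limits of the cluster boundaries of critical lattice models \cite{Sh,SW}. The loops are simple in the dilute regime $\kappa\le4$, and they touch themselves in the dense regime $\kappa>4$. They are expected to describe a CFT of central charge
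\begin{equation}\label{cc}
c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa}.
\end{equation}
One should therefore be able to read $T(w)$ from the loops near $w$.

For SLE$_{8/3}$, where $c=0$, such a description was found on the boundary by Friedrich and Werner \cite{FW}, and in the bulk by Doyon, Riva and Cardy \cite{DRC}. Doyon \cite{D1} extended it to dilute CLE. He forces a loop to follow a small ellipse and takes the second Fourier coefficient in the direction of the ellipse. He derives the Ward identities for one insertion, and the transformation law with some constant $c$. The derivation assumes a conformally invariant CLE on annuli and on the sphere, together with four hypotheses, one of which is that probabilities are differentiable under conformal deformations. He lists as open problems the proof of the hypotheses, the value of $c$, and multiple insertions. Descendant fields are treated in \cite{D2}, again in an axiomatic setting.

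Much has been proved since. CLE on the sphere exists and is M\"obius invariant \cite{KW,MWW,GMQ}. The intensity of its loops is Zhan's SLE loop measure \cite{Zhan,ACSW}, whose behaviour in thin tubes was found by Carfagnini and Wang \cite{CW}. Baverez and Jego \cite{BJ}, and Gordina, Qian and Wang \cite{GQW}, obtained integration by parts formulas and Virasoro representations for a single simple loop. Jin, Sun and Wu \cite{JSW} proved Ward identities for measures on finitely many simple SLE loops, and applied them to CLE two-point functions. In these works the Virasoro generators are differential operators, which act on smooth functions of finitely many loops. Stress-energy tensors have also been studied for the Gaussian free field \cite{KM}, the lattice $O(n)$ model \cite{CGS} and the Brownian loop soup \cite{CFGK}. As far as we know, there has been no unconditional construction of $T$ as a field of the full ensemble.

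In the present paper we give one, in both regimes, with the central charge \eqref{cc} and with any number of insertions. The tensor that we obtain is an ordinary random variable, with no renormalization left to perform. Differentiability of probabilities is a conclusion rather than an assumption.

We start from the idea of \cite{DRC,D1} that a conformal map with a pole can act on a configuration if the pole is hidden in a hole. Here the hole is the filling of a CLE loop, and the cost of deforming it is known from \cite{Zhan,GQW}. The difficulty is that a hole of radius $r$ costs $r^{-2}$, whereas the probability that $w$ has no hole of that size decays only like a small power of $r$. We get around this with Cauchy's formula. If there is no hole around $w$, we replace the pole at $w$ by an average of poles at other points, and try again there with a smaller radius. Failing at many points is so unlikely that the resulting series converges in every $L^p$.

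The paper is organized as follows. Section \ref{sres} states the results. Section \ref{sCLE} collects the known properties of CLE that we use. Section \ref{sholes} bounds the probability that several points all lack a hole. Section \ref{sT} defines the stress-energy tensor and proves the theorems. Section \ref{sdisc} discusses universality and what remains open.

\section{General description and main results}\label{sres}

\subsection{Loops, holes and supports}

We fix $\kappa\in(8/3,8)$, and $c$ is always given by \eqref{cc}. A \emph{region} is a simply connected open set $C\subseteq\C$, the plane included. We write $P_C$ and $\E_C$ for the law of nested CLE$_\kappa$ in $C$ and its expectation. The law $P_\C$ is also the CLE on the sphere $\hC$. Conformal maps are injective. The letter $M$ denotes constants that may change from line to line.

A loop \emph{surrounds} a point if its winding number around the point is odd. The components of the complement of a loop in $\hC$ are its \emph{cells}. If a loop does not touch $\p C$, the complement of its cell containing $\infty$ is called a \emph{hole}. Holes are closed Jordan domains. For $\kappa\le4$, a hole is a loop together with its interior.

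For a region or a hole $D\ne\C$, let $\psi$ map its interior conformally onto the upper half-plane $\uH$, and put
\[
\sigma_D(z)=\{\psi,z\},\qquad \{\psi,z\}=\frac{\psi'''(z)}{\psi'(z)}-\frac32\Big(\frac{\psi''(z)}{\psi'(z)}\Big)^2 .
\]
We set $\sigma_\C=0$.

For disjoint finite sets $\mathbf x,\mathbf y$ with $|\mathbf x|\ge2$, the \emph{count} $n(\mathbf x,\mathbf y)\in\{0,1,\dots,\infty\}$ is the number of loops that surround every point of $\mathbf x$ and no point of $\mathbf y$.

\begin{defi}
A random variable $F$ is \emph{supported in} $A$ if it is a measurable function of the counts $n(\mathbf x,\mathbf y)$ with $\mathbf x,\mathbf y\subset A$. If $g$ is injective on $A$, then $g\cdot F$ is the same function of the counts $n(g\mathbf x,g\mathbf y)$.
\end{defi}

If $g$ is a homeomorphism between regions, then $(g\cdot F)(\Gamma)=F(g^{-1}\Gamma)$ for a configuration $\Gamma$. The definition also makes sense when $g$ is only defined near $A$, as the Ward identities require. A variable supported in $A$ may depend on the holes inside a region contained in $A$ (Section \ref{stest}), and on how loops connect outside $A$. It may not otherwise depend on the shape of a loop away from $A$, which the notion of support in \cite{D1} would allow. A basic example is the event that some loop separates $x_1,\dots,x_j$ from $x_{j+1},\dots,x_N$.

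\subsection{Results}

\subsubsection{A local random variable}

Definition \ref{defT} below gives an explicit complex function $\bT$ of the holes contained in the unit disk $\uD$. A \emph{chart} at $w$ is a conformal map $f$ from a region $U\ni w$ onto $\uD$, with $f(w)=0$. We write $\bT\circ f$ for $\bT$ evaluated on the images under $f$ of the holes contained in $U$, and we define
\begin{equation}\label{Tf}
T^f(w)=f'(w)^2\;\bT\circ f+\frac c{12}\{f,w\}.
\end{equation}
The region $U$ can be as small as we like.

An \emph{observable} supported in a compact set $A$ is the product of a bounded variable supported in $A$ and finitely many variables $T^f$ or $\overline{T^f}$ whose charts are defined on subsets of $A$.

\subsubsection{Main result 1: the stress-energy tensor}

For $w\in C$ and small $t\in\C$, put
\begin{equation}\label{gt}
g_t(\xi)=\xi+\frac t{w-\xi},\qquad C_t=\hC\setminus g_t(\hC\setminus C).
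\end{equation}
Following \cite{D1}, we define the conformal derivative, which acts both on $F$ and on the boundary:
\[
\Delta_w\E_C[F]=\frac{\p}{\p t}\Big|_{t=0}\E_{C_t}[g_t\cdot F].
\]
Here $\p/\p t=\frac12(\p_{\Re t}-i\p_{\operatorname{Im}t})$.

\begin{theorem}\label{thmain}
Let $8/3<\kappa<8$, let $C$ be a region, and let $f:U\to\uD$ be a chart at $w$ with $U\subset C$.
\begin{enumerate}
\item[(i)] For every $p<\infty$, $\E_C|\bT\circ f|^p$ is bounded by a constant that depends only on $p$ and $\kappa$.
\item[(ii)] For every observable $F$ supported in a compact subset of $C\setminus\overline U$, the derivative $\Delta_w\E_C[F]$ exists, and
\begin{equation}\label{ward}
\E_C[T^f(w)F]=\Delta_w\E_C[F]+\frac c{12}\sigma_C(w)\,\E_C[F].
\end{equation}
\end{enumerate}
\end{theorem}

The right-hand side does not involve $f$. We denote it by $\langle T(w)F\rangle_C$. Taking $F=1$ gives the one-point function $\frac c{12}\sigma_C(w)$. If $F$ is a bounded function of the counts formed from points $x_1,\dots,x_N$, then \eqref{ward} on the half-plane reads
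\[
\langle T(w)F\rangle_\uH=\sum_{j=1}^N\Big(\frac1{w-x_j}\frac\p{\p x_j}+\frac1{w-\bar x_j}\frac\p{\p\bar x_j}\Big)\E_\uH[F].
\]
On the plane the second term in the bracket is absent.

\subsubsection{Main result 2: conformal differentiability}

\begin{theorem}\label{thdiff}
Let $F$ be an observable supported in a compact set $A$, and let $O\subset C$ be an open neighbourhood of $A$. Let $g_s:O\to C$ be conformal maps that depend smoothly on $s$ near $0\in\mathbb R^d$, with $g_0=\id$. Then $s\mapsto\E_C[g_s\cdot F]$ is $C^\infty$, and its derivatives are locally bounded by constants that do not depend on $C$. For $d=1$,
\begin{equation}\label{gen}
\frac d{ds}\Big|_{s=0}\E_C[g_s\cdot F]=\E_C\Big[F\cdot2\Re\frac1{2\pi i}\oint_{\p O'}\dot g_0(z)\,T(z)\,dz\Big].
\end{equation}
Here $O'$ is any smoothly bounded open neighbourhood of $A$ with compact closure in $O$, and $T(z)$ is defined with affine charts of a fixed small radius.
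\end{theorem}

In particular, the probability of any event defined by the counts of $N$ distinct points is a $C^\infty$ function of these points.

\subsubsection{Main result 3: multiple insertions}

Let $F$ be an observable supported in a compact set $A\subset C$. For distinct $w_1,\dots,w_n\in C\setminus A$, choose charts whose domains have disjoint compact closures in $C\setminus A$, and put
\[
\langle T(w_1)\cdots T(w_n)F\rangle_C=\E_C[T^{f_1}(w_1)\cdots T^{f_n}(w_n)F].
\]

\begin{theorem}\label{thmulti}
These correlation functions do not depend on the charts, and they are holomorphic in the $w_j$. They satisfy
\begin{multline}\label{rec}
\Big\langle T(w)\prod_jT(w_j)F\Big\rangle_C=\sum_j\frac{c/2}{(w-w_j)^4}\Big\langle\prod_{i\ne j}T(w_i)F\Big\rangle_C\\
+\Big[\Delta_w+\frac c{12}\sigma_C(w)+\sum_j\Big(\frac2{(w-w_j)^2}+\frac1{w-w_j}\frac\p{\p w_j}\Big)\Big]\Big\langle\prod_jT(w_j)F\Big\rangle_C,
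\end{multline}
where $\Delta_w$ acts on $C$ and $F$ with the $w_j$ held fixed. For every conformal map $g:C\to\C$,
\begin{equation}\label{transf}
\Big\langle\prod_jT(w_j)F\Big\rangle_C=\Big\langle\prod_j\Big(g'(w_j)^2\,T(g(w_j))+\frac c{12}\{g,w_j\}\Big)\,g\cdot F\Big\rangle_{g(C)} .
\end{equation}
\end{theorem}

\subsubsection{Main result 4: small ellipses}

Fix $b>1$ and consider the ellipse $\{w+\ep e^{i\theta}(be^{i\alpha}+b^{-1}e^{-i\alpha}):\alpha\in\mathbb R\}$. Let $\cE_\eta(w,\ep,\theta)$ be the event that the boundary of some hole lies between this ellipse and the one with $(1-\eta)b$ in place of $b$, and separates the two. Put
\[
T_{\ep,\eta}(w)=\frac1{2\pi\ep^2}\int_0^{2\pi}e^{-2i\theta}\,\frac{\mathbf 1[\cE_\eta(w,\ep,\theta)]}{P_\C(\cE_\eta(0,1,0))}\,d\theta .
\]
For $\kappa\le4$ this is the regularized tensor of \cite{D1}.

\begin{theorem}\label{thell}
For every observable $F$ supported away from $w$,
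\[
\lim_{\ep\to0}\lim_{\eta\to0}\E_\C[T_{\ep,\eta}(w)F]=\langle T(w)F\rangle_\C .
\]
The same holds for several insertions at distinct points, when their limits are taken one after the other in any order.
\end{theorem}

The field of \cite{D1} on the sphere therefore has two-point function $\frac c2(w-w')^{-4}$, with $c$ given by \eqref{cc}. In regions with a boundary we work only with $T^f$, and we do not prove that the ellipse limit exists there.

\section{Conformal loop ensembles}\label{sCLE}

We write $\CR(D,z)$ for the conformal radius, and $G_D$ for the Green function, normalized by $G_D(z,z')\sim-\log|z-z'|$.

\subsection{Nesting and exploration}\label{sexpl}

CLE is conformally invariant. It is locally finite: in the disk or on the sphere, only finitely many loops have diameter above a given size \cite{Sh,SW,MS3,MS4}. A fixed point almost surely lies on no loop.

The successive loops surrounding $z$ define a decreasing sequence of cells containing $z$, which we call the \emph{cells around} $z$. Each of them contains a new CLE. The decrements of their log-conformal radii are independent and identically distributed, with a density and an exponential moment \cite{SSW}.

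For $C\neq\C$, the ensemble is traced by a branching SLE$_\kappa(\kappa-6)$; see \cite{Sh,SW,SSW}. The branch aimed at $z$ is a radial Loewner chain $D_t(z)$. It carries an angle $\vartheta_t(z)\in[0,2\pi]$, which is instantaneously reflected at $0$ and is reset to $0$ whenever it reaches $2\pi$. At the reset times, $D_t(z)$ runs through the cells around $z$. Two branches agree until their targets are disconnected, and they are conditionally independent afterwards.

To follow points $z_1,\dots,z_m$, we explore one component at a time. Let $\CR_t$ and $G_t$ refer to the unexplored components, with $G_t=0$ for points in different components. Let $\pi_j(t)\ge0$ be the Poisson kernel between the tip and $z_j$, normalized to match the time parametrization. We set $\pi_j=0$ if $z_j$ is not in the component being explored. Hadamard's formula gives
\begin{equation}\label{had}
d\log\CR_t(z_j)=-\pi_j^2\,dt,\qquad dG_t(z_i,z_j)\le-\pi_i\pi_j\,dt .
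\end{equation}
Write $\vartheta^j=\vartheta_t(z_j)$. By the diffusion equation of \cite{SSW} and the change of coordinates of \cite{ScW}, there is one Brownian motion $X$ such that, between resets,
\begin{equation}\label{sde}
d\varphi(\vartheta^j)=\pm\sqrt\kappa\,\varphi'(\vartheta^j)\pi_j\,dX+\mathcal L\varphi(\vartheta^j)\pi_j^2\,dt,\qquad
\mathcal L=\frac\kappa2\p_\vartheta^2+\frac{\kappa-4}2\cot\frac\vartheta2\;\p_\vartheta ,
\end{equation}
for every smooth even function $\varphi$ on $(-2\pi,2\pi)$.

\subsection{The Riemann sphere}\label{ssphere}

The law $P_\C$ is the limit of CLE in large domains, and it is M\"obius invariant. See \cite{MWW}, \cite[Theorem 1]{KW} for $\kappa\le4$, and \cite[Theorem 1.1]{GMQ} for $\kappa>4$. It has the following Markov property.

\begin{quote}
Choose a loop and one of its cells $D$ according to the counting measure. Given the loop, $D$, and the loops that are not in $\overline D$, the other loops in $\overline D$ form a CLE in $D$.
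\end{quote}

For the cells around $0$ this is part of the construction \cite{KW}, \cite[Lemma 2.9]{GMQ}. It extends to every cell by M\"obius invariance: send a point of the cell to $0$, and a point whose winding number has the opposite parity to $\infty$.

Fix a point $z$, and let $\nu$ be the intensity measure of the boundaries of the cells that contain $z$. By \cite[Theorems 1.1 and 1.2]{ACSW}, $\nu$ is a constant multiple of Zhan's SLE$_{\tilde\kappa}$ loop measure, where $\tilde\kappa=\min(\kappa,16/\kappa)$. It is a M\"obius invariant $\sigma$-finite measure on Jordan curves, and it does not depend on $z$. Formula \eqref{cc} gives the same value at $\kappa$ and at $\tilde\kappa$.

\subsection{Conformal restriction}

Let $g_t$ be as in \eqref{gt}, with its pole at $z$, and let $|t|<\varrho^2$. Then $g_t$ is conformal on $V=\hC\setminus\overline{B(z,\varrho)}$. We extend it to a quasiconformal map of the sphere by setting $g_t(\xi)=\xi-t\,\overline{(\xi-z)}/\varrho^2$ on the disk. There its Beltrami coefficient is $-t/\varrho^2$.

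The restriction property of the loop measure \cite{Zhan} says that, for curves $\gamma\subset V$,
\begin{equation}\label{restr}
\nu(g_t(d\gamma))=J_t(\gamma)\,\nu(d\gamma),\qquad
\log J_t(\gamma)=\frac c2\Big(\Lambda^*(\gamma,V^c)-\Lambda^*\big(g_t\gamma,(g_tV)^c\big)\Big).
\end{equation}
Here $\Lambda^*$ is the normalized Brownian loop mass of \cite{FL}. Its first variation is computed in \cite[Section 3.1]{GQW}. Let $\mu$ be a Beltrami coefficient with compact support in one side $D$ of a Jordan curve $\gamma$, and suppose that it vanishes on $V$. Under the quasiconformal maps with coefficient $s\mu$, the derivative of $\Lambda^*(\gamma,V^c)$ at $s=0$ is $\frac1{3\pi}\Re\int\mu\,\sigma_D$.

For $D\supset B(z,2\varrho)$ we obtain, as $t\to0$ along any line,
\begin{equation}\label{firstvar}
J_t(\p D)=1+\frac c6\Re\big(t\,\sigma_D(z)\big)+o(|t|),\qquad|\log J_t(\p D)|\le M|t|/\varrho^2 .
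\end{equation}
The second estimate is uniform in $D$. It follows by applying the variation formula at each point of the segment $[0,t]$, together with the Kraus--Nehari bound
\begin{equation}\label{nehari}
|\sigma_D(\xi)|\le6\operatorname{dist}(\xi,\p D)^{-2}.
\end{equation}

\subsection{Test variables}\label{stest}

The counts formed from a countable dense subset of a region $U$ determine, for each loop that enters $U$, which points of the subset it surrounds. Every point of a loop is a limit of points that the loop surrounds. So a loop that enters $U$ is contained in $U$ exactly when its surrounded points form a relatively compact subset of $U$, and its hole is then the filling of their closure. Hence a function $H$ of the holes contained in $U$ is almost surely equal to a variable supported in $U$. Moreover $g\cdot H=H\circ g^{-1}$ almost surely, for every conformal map $g$ on $U$.

A \emph{test variable} in an open set $O$ is a linear combination of variables
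\[
F=\int\varphi(x)\,\Theta(x)\,d^2x_1\cdots d^2x_m,\qquad\varphi\in C_c^\infty(O^m),
\]
where $\Theta(x)$ is a fixed bounded function of the counts formed from $x_1,\dots,x_m$. After a change of variables, a conformal map acts only on $\varphi$. So $g\cdot F$ is a test variable which depends smoothly on $g$, with deterministic bounds on the derivatives. For a holomorphic function $u$ we write
\[
\nabla_uF=\p_t\big|_{t=0}(\id+tu)\cdot F,\qquad\bar\nabla_uF=\p_{\bar t}\big|_{t=0}(\id+tu)\cdot F .
\]
These are respectively linear and antilinear in $u$.

By local finiteness, for fixed distinct points $x_i$, almost surely $\Theta(x')=\Theta(x)$ for all $x'$ close to $x$. So $g\cdot\Theta(x)$ is a bounded almost sure limit of variables $g\cdot F_n$, where the test variables $F_n$ do not depend on $g$. The monotone class theorem gives the following \emph{extension principle}. A linear identity between expectations $\E_C[Y\,g\cdot F]$ with integrable $Y$, or between absolutely convergent integrals of such expectations, extends from test variables in $O$ to all bounded variables supported in $O$. In particular, test variables are dense among the square-integrable variables supported in $O$.

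\section{Holes near several points}\label{sholes}

Let $\cB(z,r,d)$ be the event that no hole $K$ satisfies $B(z,r)\subset K\subset B(z,d)$. The aim of this section is the following estimate, whose exponent grows linearly with the number of points.

\begin{propo}\label{propmulti}
There is $\lambda>0$, and for each $m$ there is $M$, with the following property. Let $C$ be a region and $0<r<d<1$. Let $B(z_1,d),\dots,B(z_m,d)$ be disjoint disks in $C$, with $|z_i-z_j|\le1$. Then
\[
P_C\Big(\bigcap_{j=1}^m\cB(z_j,r,d)\Big)\le M\,d^{-M}\,r^{\lambda m}.
\]
\end{propo}

We need three lemmas. The first two are close to estimates in \cite{MWW}. In the third, cross-variations are controlled by the Green function, as in the couplings of SLE with the free field \cite{SS}.

\begin{lemma}\label{lemone}
There are $\alpha>0$ and $M$ such that $P_D(\cB(z,r,d))\le M(r/d)^\alpha$ for every region $D\neq\C$ and all $r<d\le\CR(D,z)$.
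\end{lemma}

\begin{proof}
By local finiteness there is $n_0$ such that, in $\uD$, the $n_0$-th loop surrounding $0$ lies in $B(0,1/4)$ with positive probability. Start from the first cell around $z$ with conformal radius at most $d$, and look at successive blocks of $n_0$ cells. By conformal invariance and Koebe's growth theorem, each block ends with a loop inside $B(z,d)$ with a fixed positive probability.

The number of blocks needed has a geometric tail. The initial overshoot and the decrements have exponential moments. So $\log(d/\CR)$, for the cell of the loop found, has a uniformly bounded exponential moment. The hole of this loop contains $B(z,\CR/4)$.
\end{proof}

\begin{lemma}\label{lemsep}
For every $L$ there is $M$ such that, in any region $D\ne\C$, the $k$-th cell around $z$ contains $z'$ with probability at most $e^{MG_D(z,z')}e^{-Lk}$.
\end{lemma}

\begin{proof}
Let $D'$ be the first cell around $0$ in $\uD$. We claim that for each $p>0$ there is $\delta>0$ such that
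\[
P_\uD\big(x\in D',\ G_\uD(0,x)-G_{D'}(0,x)<\delta\big)\le p\qquad\text{for all }x\in\uD\setminus\{0\}.
\]
By rotation invariance, and since $1\notin\overline{D'}$ almost surely, there is $x_0<1$ with $P_\uD(x\in D')\le p$ for $|x|>x_0$. For $|x|\le x_0$, the difference of Green functions is the integral of $G_\uD(\cdot,x)$ against harmonic measure in $D'$ seen from $0$. It is at least the integral of $\min_{|x|\le x_0}G_\uD(\cdot,x)$, which is almost surely positive. This proves the claim.

Among the first $k$ cells, at most $G_D(z,z')/\delta$ decrease the Green function by $\delta$ or more. The probability in the lemma is therefore at most $2^kp^{\,k-G_D(z,z')/\delta}$. Take $p=e^{-L}/2$.
\end{proof}

\begin{lemma}\label{lemsuper}
There is $\lambda_1>0$, and for each $m$ there is $\omega$, with the following property. Let $\tau$ be a stopping time of the exploration at which $z_1,\dots,z_m$ lie in one component. Let $D_j$ be the $k$-th cell around $z_j$ found after $\tau$. Then
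\[
\E\Big[\prod_{j=1}^m\Big(\frac{\CR_\tau(z_j)}{\CR(D_j,z_j)}\Big)^{\lambda_1}\,\Big|\,\mathcal F_\tau\Big]\le2^{m(k+1)}\exp\Big(\omega\sum_{i<j}G_\tau(z_i,z_j)\Big).
\]
\end{lemma}

\begin{proof}
Fix $0<\beta<\min(1,8/\kappa-1)$. Put $x=\cos(\vartheta/4)$ and $\varphi=1+x^\beta\in[1,2]$. A direct computation gives
\[
\mathcal L\varphi=-\frac\beta{32}\,x^{\beta-2}\Big((8-\kappa-\kappa\beta)(1-x^2)+(3\kappa-8)x^2\Big)\le-4\lambda_1x^{\beta-2}
\]
for some $\lambda_1>0$. This is where we use $8/3<\kappa<8$. It follows that $\mathcal L\varphi/\varphi+\lambda_1\le-\lambda_1x^{\beta-2}$. We also have $|\varphi'/\varphi|\le x^{\beta-1}$.

Let $n_j(t)$ be the number of resets of $\vartheta^j$ since $\tau$, and stop the branch aimed at $z_j$ when $n_j=k$. Since $\varphi(2\pi)=1$ and $\varphi(0)=2$, the process $2^{-n_j}\varphi(\vartheta^j)$ is continuous. Consider
\[
Z_t=\exp\Big(\omega\sum_{i<j}G_t(z_i,z_j)\Big)\prod_j2^{-n_j}\varphi(\vartheta^j)\,\CR_t(z_j)^{-\lambda_1}.
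\]
Write $x_j=\cos(\vartheta^j/4)$ and $q_j=x_j^{\beta-2}\pi_j^2$. By \eqref{had} and \eqref{sde}, the drift of $dZ/Z$ is at most
\[
-\lambda_1\sum_jq_j+\sum_{i<j}\Big(\kappa\,(x_ix_j)^{\beta/2}\sqrt{q_iq_j}-\omega\,\pi_i\pi_j\Big).
\]
Choose $x_*\in(0,1)$ with $\kappa x_*^{\beta/2}\le2\lambda_1/m$, and put $\omega=\kappa x_*^{2\beta-2}$. If $\min(x_i,x_j)\le x_*$, the term indexed by $(i,j)$ is at most $\lambda_1(q_i+q_j)/m$. Otherwise it is at most $0$. The drift is therefore nonpositive, and $Z$ is a nonnegative supermartingale. Comparing its initial and final values gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propmulti}]
The constants will not depend on $C$. The case $C=\C$ thus follows from the others by conditioning on a large cell.

Let $\tau$ be the first time at which $\CR_t(z_1)\le8$. Either $\tau=0$, or $D_\tau(z_1)\supset B(z_1,2)$. In both cases the points lie in one component and $\CR_\tau(z_j)\ge d$. Koebe's growth theorem gives $G_\tau(z_i,z_j)\le\log(M/d)$.

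Let $a=\lambda_1/(4\log2)$ and $k=\lceil a\log(1/r)\rceil$, and let $D_j$ be the $k$-th cell around $z_j$ found after $\tau$. There are three cases.

\emph{Two of the $D_j$ coincide.} By Lemma \ref{lemsep} with $L=m/a$, applied from the first cell found after $\tau$, this has probability at most $Md^{-M}r^m$.

\emph{At least $m/2$ of the points have $\CR(D_j,z_j)\le r^{1/2}$.} Apply Lemma \ref{lemsuper} and Markov's inequality to each set of $\lceil m/2\rceil$ points. The probability is at most
\[
Md^{-M}\big(2^kr^{\lambda_1/2}\big)^{\lceil m/2\rceil}\le Md^{-M}r^{\lambda_1m/8}.
\]

\emph{Neither of these occurs.} The cells $D_j$ then contain conditionally independent ensembles, and at least $m/2$ of them have conformal radius above $r^{1/2}$. For each of those, Lemma \ref{lemone} bounds the conditional probability of $\cB(z_j,r,d)$ by $M(r^{1/2}/d)^\alpha$. This case contributes at most $Md^{-M}r^{\alpha m/4}$.
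\end{proof}

\section{The stress-energy tensor}\label{sT}

\subsection{Integration by parts}

Let $g_t$ have its pole at $z\in C$, and extend it quasiconformally as before. Composing it with a suitably normalized conformal map $C_t\to C$ gives a quasiconformal map $\hat g_t:C\to C$. By conformal invariance,
\[
\E_{C_t}[g_t\cdot F]=\E_C[\hat g_t\cdot F].
\]
Away from $B(z,\varrho)$, the map $\hat g_t$ is conformal and depends smoothly on $t$ \cite{AB}. Schiffer's interior variation formula \cite[Chapter 7]{Ahl} reads $\hat g_t=\id+t\,x_z+\bar t\,y_z+O(|t|^2)$, where, with $\psi:C\to\uH$ conformal,
\begin{equation}\label{schiffer}
x_z(\xi)=\frac{\psi'(z)^2}{\psi'(\xi)\,(\psi(z)-\psi(\xi))},\qquad
y_z(\xi)=\frac{\overline{\psi'(z)}^{\,2}}{\psi'(\xi)\,(\overline{\psi(z)}-\psi(\xi))}.
\end{equation}
Put $v_z(\xi)=1/(z-\xi)$. For $C=\C$ we have instead $\hat g_t=g_t$, $x_z=v_z$ and $y_z=0$. In all cases $x_z(\xi)-v_z(\xi)$ is holomorphic in $(z,\xi)\in C^2$, and $y_z(\xi)$ is holomorphic in $(\bar z,\xi)$. We write
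\[
\cD_z=\p_t\big|_{t=0}\,\hat g_t\cdot{}=\nabla_{x_z}+\bar\nabla_{y_z}.
\]
For a test variable $F$, the function $z\mapsto\cD_zF$ is holomorphic off the support of $F$.

For a hole $K$, let $\Gamma^K$ be the set of loops that are not contained in $K$. The next lemma extends to the whole ensemble the one-loop formulas of \cite{BJ,GQW}.

\begin{lemma}\label{lemibp}
There is a bounded Jordan domain $C_0$ such that the following holds for $C\in\{\C,C_0\}$ and almost every $z\in C$. Let $\Phi(K,\Gamma^K)$ be a measurable function that vanishes unless $K\supset B(z,2\varrho)$, for some rational $\varrho>0$, and suppose that $\sum_K|\Phi|$ is bounded. Put $H=\sum_K\Phi$. Assume that $|\hat g_t\cdot H-H|\le M|t|$, and that $t\mapsto\hat g_t\cdot H$ is almost surely differentiable at $0$. Then
\begin{equation}\label{ibp}
\E_C[\cD_zH]+\frac c{12}\sigma_C(z)\,\E_C[H]=\frac c{12}\,\E_C\Big[\sum_K\sigma_K(z)\,\Phi(K,\Gamma^K)\Big].
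\end{equation}
\end{lemma}

\begin{proof}
Fix $z$, $\varrho$ and $t$. Under $P_\C$, the boundaries of holes have intensity $\nu$, and given $K$ the configuration $\Gamma^K$ is a CLE in $\hC\setminus K$ (Section \ref{ssphere}). If $K\supset B(z,2\varrho)$, then $g_t$ is conformal on $\hC\setminus K$. So \eqref{restr} and conformal invariance give
\begin{equation}\label{qs}
\E_\C\Big[\sum_K\Phi(g_t^{-1}K,g_t^{-1}\Gamma^K)\Big]=\E_\C\Big[\sum_KJ_t(\p K)\,\Phi(K,\Gamma^K)\Big].
\end{equation}

Now take $\Phi=\sum_D\Xi(D,K,\Gamma^K_D)$ with $\Xi\ge0$. The sum is over the bounded cells $D\supset K$, and $\Gamma_D^K$ consists of the other loops of $\Gamma^K$ in $\overline D$. Apply the Markov property to $D$ on both sides of \eqref{qs}. On the left, also change variables in $\p D$ by \eqref{restr}. This gives
\[
\int\nu(d\p D)\,J_t(\p D)\,\E_{D_t}\Big[\sum_K\Xi(D,g_t^{-1}K,g_t^{-1}\Gamma^K)\Big]
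=\int\nu(d\p D)\,\E_D\Big[\sum_KJ_t(\p K)\,\Xi(D,K,\Gamma^K)\Big].
\]
The function $\Xi$ is arbitrary. Hence, for $\nu$-almost every $D\supset B(z,2\varrho)$, and for all $\Phi$ simultaneously,
\begin{equation}\label{qd}
J_t(\p D)\,\E_D\Big[\hat g_t\cdot\sum_K\Phi\Big]=\E_D\Big[\sum_KJ_t(\p K)\,\Phi\Big].
\end{equation}
By Fubini's theorem we can choose one domain $D=C_0$ for which \eqref{qd} holds for almost every $z$, all rational $\varrho$, and all small $t\in\mathbb Q+i\mathbb Q$. Differentiate \eqref{qs} or \eqref{qd} at $t=0$ along the real and imaginary axes. By \eqref{firstvar} and dominated convergence, the result is \eqref{ibp}.
\end{proof}

\subsection{Definition and moments}

We first define a regularized indicator of the presence of a hole. Fix a point $\zeta$ and radii $r<d/9$. The holes with $\zeta$ in their interior are nested. For such a hole $K$, let
\[
\rho_K=\operatorname{dist}(\zeta,\p K),\qquad R_K=\max_{\xi\in K}|\xi-\zeta|,
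\]
and let $K^+$ be the next larger hole. Choose smooth monotone functions $\phi_{\rm in}$ and $\phi_{\rm out}$ as follows. The first rises from $0$ to $1$ on $[r,2r]$, with slope at most $2/r$. The second falls from $1$ to $0$ on $[d/2,d]$, with slope at most $4/d$ in absolute value. Put
\begin{equation}\label{chi}
\chi_K=\big(\phi_{\rm out}(R_K)-\phi_{\rm out}(R_{K^+})\big)\,\phi_{\rm in}(\rho_K)\ge0,\qquad N=\sum_K\chi_K,
\end{equation}
with $\phi_{\rm out}(R_{K^+})=0$ if there is no $K^+$. The weight $\chi_K$ is a function of $(K,\Gamma^K)$, and it only involves holes inside $B(\zeta,d)$. Equivalently,
\[
N=\iint\phi_{\rm in}'(\rho)\,|\phi_{\rm out}'(R)|\;\mathbf 1[\text{some $K$ has $\rho_K\ge\rho$ and $R_K\le R$}]\,d\rho\,dR .
\]
We use three properties of $N$.
\begin{enumerate}
\item[(a)] $0\le N\le1$. Outside the event $\cB(\zeta,3r,d/3)$ we have $N=1$, and this persists under small deformations.
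\item[(b)] A homeomorphism that moves the points of the annulus $r/2\le|\xi-\zeta|\le2d$ by at most $\delta<r/4$ changes $N$ by at most $M\delta/r$. This follows from the integral formula.
\item[(c)] For almost every $\zeta$, every hole boundary has a unique nearest point and a unique farthest point from $\zeta$, by Rademacher's theorem. Then $\rho_K$, $R_K$ and the finite sum $N$ are differentiable under deformations. The derivative $\nabla_uN$ is a finite linear combination of values of $u$ on the annulus in (b), and it is at most $Mr^{-1}$ times the supremum of $|u|$ there.
\end{enumerate}

For $k\ge1$, let $\ell_k$ be the uniform probability measure on the annulus
\[
\mathbb A_k=\{\tfrac12-4^{-k}<|\zeta|<\tfrac12-\tfrac12\,4^{-k}\},
\]
and put $d_k=4^{-k-3}$ and $r_k=d_ke^{-k^3}/10$. For $\zeta_k\in\mathbb A_k$, the disks $B(\zeta_k,2d_k)$ are disjoint and lie in $B(0,1/2)$. Let $\chi^k_K$, $N_k$ and $\cB_k=\cB(\zeta_k,3r_k,d_k/3)$ be the objects above for $(\zeta_k,r_k,d_k)$. With $\zeta_0=0$ and $W_0=1$, define
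\[
W_k=\prod_{i=1}^k(1-N_i),\qquad d\Pi_k=\prod_{i=1}^k\frac{\zeta_i}{\zeta_i-\zeta_{i-1}}\,\ell_i(d\zeta_i).
\]
The complex measure $\Pi_k$ has total variation at most $4^{k^2}$. For $q$ holomorphic in $\uD$, Cauchy's formula gives
\begin{equation}\label{cauchy}
\int q(\zeta_k)\,\frac{\zeta_k}{\zeta_k-\zeta_{k-1}}\,\ell_k(d\zeta_k)=q(\zeta_{k-1}).
\end{equation}

\begin{defi}\label{defT}
The stress-energy tensor in the unit disk is
\[
\bT=\sum_{k\ge1}\int S_k\,d\Pi_k,\qquad
S_k=\frac c{12}\,W_{k-1}\sum_K\chi_K^k\,\sigma_K(\zeta_k)-\nabla_{v_{\zeta_k}}(W_{k-1}N_k).
\]
\end{defi}

The factor $W_{k-1}$ records that the first $k-1$ attempts to find a hole have failed.

\begin{proof}[Proof of Theorem \ref{thmain}(i)]
By (a), (c) and \eqref{nehari},
\begin{equation}\label{Sk}
|S_k|\le Mk\,r_k^{-2}\,\mathbf 1[\cB_1\cap\dots\cap\cB_{k-1}].
\end{equation}
By scaling we may assume that $|f'(w)|=4$. On $B(0,1/2)$, the map $f^{-1}$ then distorts distances by universally bounded factors, and its image has diameter at most $1$.

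Fix $m$, and apply Proposition \ref{propmulti} to the points $f^{-1}(\zeta_i)$ with $k-m<i\le k$, taking $r=Mr_{k-m}$ and $d=d_k/M$. For large $k$, the probability that the image configuration lies in $\cB_1\cap\dots\cap\cB_k$ is at most $M_m\,4^{kM_m}e^{-\lambda m(k-m)^3}$. Since $m$ is arbitrary, for every $L$ there is $M_L$ with
\begin{equation}\label{tail}
P_C\big(f(\Gamma)\in\cB_1\cap\dots\cap\cB_k\big)\le M_L\,e^{-Lk^3},
\end{equation}
uniformly in $C$, $f$ and the $\zeta_i$. The factors $r_k^{-2}$ and $4^{k^2}$ are $e^{O(k^3)}$. So the series defining $\bT\circ f$ converges absolutely in every $L^p(P_C)$, with uniform bounds.
\end{proof}

The chain rule for the Schwarzian derivative gives, for $g$ conformal on $U$,
\begin{equation}\label{cov}
g\cdot T^f(w)=g'(w)^2\,T^{f\circ g^{-1}}(g(w))+\frac c{12}\{g,w\}.
\end{equation}
Also $g\cdot(\bT\circ f)=\bT\circ f\circ g^{-1}$. So for every observable $F$, all moments of $g\cdot F$ under $P_C$ are bounded uniformly in $g$ and $C$.

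\subsection{Extended conformal Ward identities for test variables}

\begin{propo}\label{proptest}
For every region $C$, every chart $f:U\to\uD$ at $w$ with $U\subset C$, and every test variable $F$ in $C\setminus\overline U$,
\begin{equation}\label{wardtest}
\E_C[T^f(w)F]=\E_C[\cD_wF]+\frac c{12}\sigma_C(w)\,\E_C[F].
\end{equation}
\end{propo}

\begin{proof}
By \eqref{schiffer} and \eqref{cov}, both sides transform in the same way under conformal maps of $C$. We may therefore assume that $C\in\{\C,C_0\}$.

For $\zeta\in\uD$ and $z=f^{-1}(\zeta)$, put
\[
q(\zeta)=f'(z)^{-2}\Big(\cD_zF+\frac c{12}\big(\sigma_C(z)-\{f,z\}\big)F\Big).
\]
For each configuration this is holomorphic in $\zeta$, and on $|\zeta|\le1/2$ it is bounded by a constant. We have to show that $\E_C[q(0)]=\E_C[(\bT\circ f)F]$.

The push-forward under $f$ of the vector field $f'(z)^{-2}x_z$ differs from $v_\zeta$ by a field that is holomorphic on $\uD$ and depends holomorphically on $\zeta$. The push-forward of $\overline{f'(z)}^{\,-2}y_z$ is holomorphic on $\uD$ and depends antiholomorphically on $\zeta$. Let $\cR_\zeta$ be the sum of $\nabla$ along the first of these regular fields and $\bar\nabla$ along the second. For $H_k=W_{k-1}N_k$ and $z_k=f^{-1}(\zeta_k)$ we then have
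\[
f'(z_k)^{-2}\,\cD_{z_k}(H_k\circ f)=\big(\nabla_{v_{\zeta_k}}H_k+\cR_{\zeta_k}H_k\big)\circ f .
\]
By (c), $\cR_\zeta W_k$ is a holomorphic function of $\zeta\in\uD$. By (a) and (c),
\begin{equation}\label{Rbound}
|\cR_\zeta W_k|\le Mk\,r_k^{-1}\,\mathbf 1[\cB_1\cap\dots\cap\cB_k]\qquad\text{for }|\zeta|\le1/2 .
\end{equation}

Apply Lemma \ref{lemibp} at $z_k$, with $\Phi=\big((W_{k-1}\chi^k_{f(K)})\circ f\big)F$. This is a function of $(K,\Gamma^K)$. Indeed $f(K)\subset B(\zeta_k,d_k)$ whenever $\Phi\neq0$, and neither $W_{k-1}$ nor $F$ depends on the loops in that disk. The other assumptions of the lemma hold for almost every $(\zeta_1,\dots,\zeta_k)$, by (b) and (c). Multiply \eqref{ibp} by $f'(z_k)^{-2}$, and use $\sigma_K(z_k)=f'(z_k)^2\sigma_{f(K)}(\zeta_k)+\{f,z_k\}$. Omitting the compositions with $f$ from the notation, we get
\begin{equation}\label{step}
\E_C\big[q(\zeta_k)H_k+F\,\cR_{\zeta_k}H_k\big]=\E_C[S_kF].
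\end{equation}

We integrate \eqref{step} against $\Pi_k$ and sum over $k\le n$. We have $H_k=W_{k-1}-W_k$, and $W_{k-1}$ does not depend on $\zeta_k$. So by \eqref{cauchy} both sums on the left telescope:
\begin{align*}
\sum_{k\le n}\int q(\zeta_k)H_k\,d\Pi_k&=q(0)-\int q(\zeta_n)W_n\,d\Pi_n,\\
\sum_{k\le n}\int\cR_{\zeta_k}H_k\,d\Pi_k&=-\int\cR_{\zeta_n}W_n\,d\Pi_n .
\end{align*}
The two remainders tend to $0$ in $L^1$, by (a), \eqref{Rbound} and \eqref{tail}. The sum of the right-hand sides of \eqref{step} tends to $\E_C[(\bT\circ f)F]$.
\end{proof}

\subsection{Differentiability}

\begin{proof}[Proof of Theorem \ref{thdiff}]
Let $O_1$ be an open neighbourhood of $A$ with closure in $O'$. The charts on $\p O'$ are taken so small that their closed domains lie in $O\setminus\overline{O_1}$. First let $F$ be a test variable in $O_1$, and let $u$ be holomorphic on $O$. For $\xi\in O'$, Cauchy's formula gives
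\[
\frac1{2\pi i}\oint_{\p O'}u(z)\,x_z(\xi)\,dz=u(\xi).
\]
The corresponding integrals of $\bar\nabla_{y_z}F$ and of $\sigma_C(z)$ vanish, since these are holomorphic in $z\in C$. Hence \eqref{wardtest} yields
\[
\E_C[\nabla_uF]=\frac1{2\pi i}\oint_{\p O'}u(z)\,\E_C[T(z)F]\,dz .
\]
Complex conjugation gives the formula for $\bar\nabla_u$.

Let $s$ vary along one coordinate. We apply these formulas to the test variable $g_s\cdot F$, the field $\dot g_s\circ g_s^{-1}$ and the contour $g_s(\p O')$, with the charts transported by $g_s$. By \eqref{cov},
\begin{equation}\label{ode}
\E_C[g_{s_2}\cdot F]-\E_C[g_{s_1}\cdot F]=\int_{s_1}^{s_2}\E_C[g_s\cdot(Y_sF)]\,ds,\qquad
Y_s=2\Re\frac1{2\pi i}\oint_{\p O'}\frac{\dot g_s(z)}{g_s'(z)}\,T(z)\,dz .
\end{equation}
The Schwarzian term of \eqref{cov} has dropped out, because it is holomorphic in $O$.

By the extension principle, \eqref{ode} holds for all bounded $F$ supported in $O_1$. By truncation and the uniform moment bounds, it holds for all observables supported in $A$. So $s\mapsto\E_C[g_s\cdot F]$ is Lipschitz, with a constant that depends on $F$ only through its moment bounds and does not depend on $C$.

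For $z\in\p O'$, the variables $T(z)F$ and $\overline{T(z)}F$ are observables supported in one compact subset of $O$, with uniformly bounded moments. The same conclusion applies to them. The integrand in \eqref{ode} is therefore continuous. This proves \eqref{gen} and shows that the function is $C^1$. Repeating the argument with further contours in $O$ gives all derivatives, with bounds that do not depend on $C$.
\end{proof}

Applying \eqref{ode} to $g_s=\id+s(g-\id)$, on a slightly smaller neighbourhood of $A$, we also obtain
\begin{equation}\label{lip}
|\E_C[g\cdot F]-\E_C[F]|\le M\sup_O|g-\id|
\end{equation}
whenever the supremum is small enough. Here $M$ depends only on $F$ and $O$.

\begin{proof}[Proof of Theorem \ref{thmain}(ii)]
Apply Theorem \ref{thdiff} to the family $\hat g_t$, on a neighbourhood of the support of $F$ that avoids $\overline U$. It shows that $\Delta_w\E_C[F]$ exists and equals $\E_C[YF]$. The variable $Y$ is square integrable, and it is the same for all observables supported in a slightly larger compact set. So both sides of \eqref{ward} are continuous in $F$ for the $L^2(P_C)$ norm. They agree on test variables by Proposition \ref{proptest}, and these are dense.
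\end{proof}

\subsection{Multiple insertions and transformation properties}

\begin{proof}[Proof of Theorem \ref{thmulti}]
Single out one insertion. The product of the other factors is an observable, so \eqref{ward} shows that the chart of that insertion does not matter. Changing the charts one at a time, through smaller ones, proves the first statement.

For a test variable $F$, the right-hand side of \eqref{wardtest} is holomorphic in $w$. By density and Theorem \ref{thmain}(i), $\langle T(w)F\rangle_C$ is holomorphic for every observable $F$. Joint holomorphy follows from Hartogs' theorem. Equation \eqref{transf} follows from \eqref{cov} and conformal invariance.

To prove \eqref{rec}, apply \eqref{ward} to the observable $F'=\prod_jT^{f_j}(w_j)\,F$. By \eqref{cov},
\[
\E_{C_t}[g_t\cdot F']=\Big\langle\prod_j\Big(g_t'(w_j)^2\,T(g_t(w_j))+\frac c{12}\{g_t,w_j\}\Big)\,g_t\cdot F\Big\rangle_{C_t}.
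\]
The correlation functions on the right are jointly smooth in $t$ and in the positions of the insertions. This follows from Theorem \ref{thdiff}, applied to a family of maps that moves each chart independently. We may therefore differentiate with the chain rule. At $t=0$,
\[
\p_t\,g_t(w_j)=\frac1{w-w_j},\qquad\p_t\,g_t'(w_j)^2=\frac2{(w-w_j)^2},\qquad\p_t\{g_t,w_j\}=\frac6{(w-w_j)^4}.
\]
This gives \eqref{rec}.
\end{proof}

\subsection{Small ellipses}

\begin{proof}[Proof of Theorem \ref{thell}]
We use CLE in simply connected domains of $\hC$ that contain $\infty$. The inversion $\iota(\xi)=1/(\xi-w)$ turns these into regions. If $F$ is supported in $A$, it becomes an observable $\tilde F$ supported in $\tilde A=\iota(A)\cup\{0\}$, which depends only on the loops that separate points of $\tilde A$. In this way Theorem \ref{thdiff} and \eqref{lip} apply.

\emph{The limit in $\eta$.} The probability of $\cE_\eta(w,\ep,\theta)$ equals that of $\cE_\eta(0,1,0)$. It is positive, since $\nu$ gives positive mass to such tubes (see \cite{CW}). On this event, let $K$ be the innermost hole whose boundary winds in the tube. This choice depends only on $K$ and on the loops inside it. By the Markov property, $\E_\C[F\mid\cE_\eta]$ is an average of the numbers $\E_{\hC\setminus K}[F]$.

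As $\eta\to0$, the domains $\hC\setminus K$ converge in the Carath\'eodory sense to the exterior of the ellipse, uniformly in $K$. That exterior is the image of $\{|\xi-w|>b\ep\}$ under $g_{-t}$, with $t=\ep^2e^{2i\theta}$. By \eqref{lip} and conformal invariance,
\[
\lim_{\eta\to0}\E_\C[T_{\ep,\eta}(w)F]=\frac1{2\pi\ep^2}\int_0^{2\pi}e^{-2i\theta}\,h_\ep(\ep^2e^{2i\theta})\,d\theta,\qquad
h_\ep(t)=\E_{\{|\xi-w|>b\ep\}}\big[g_{-t}^{-1}\cdot F\big].
\]

\emph{Convergence of $h_\ep$.} We claim that $h_\ep(t)\to h_0(t)=\E_\C[g_{-t}^{-1}\cdot F]$ for each small $t$. After inversion, it suffices to show that $e(R)=\E_{R\uD}[\tilde F]$ tends to $\E_\C[\tilde F]$ as $R\to\infty$, for every $\tilde F$ of the type described above.

By \eqref{lip}, the function $e$ is continuous and bounded for large $R$. By \eqref{lip} and Koebe's distortion theorem,
\[
\big|\E_D[\tilde F]-e(\CR(D,0))\big|\le M/\CR(D,0)
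\]
when $\CR(D,0)$ is large. Let $D_L$ be the first cell around $0$ with conformal radius below $L$. By the renewal theorem, the law of $\log(L/\CR(D_L,0))$ under $P_{R\uD}$ converges as $R\to\infty$. The limit is its law under $P_\C$, which does not depend on $L$. When $D_L\supset\tilde A$, the variable $\tilde F$ depends only on the CLE in $D_L$. Condition on $D_L$, let $R\to\infty$, and then let $L\to\infty$. The event $\CR(D_L,0)\le\sqrt L$ is negligible by the moment bounds, and the claim follows.

\emph{The limit in $\ep$.} By Theorem \ref{thdiff}, the functions $h_\ep$ are bounded in $C^2$ on a fixed neighbourhood of $0$. The Fourier coefficient above is therefore $\p_th_\ep(0)+O(\ep^2)$, and $\p_th_\ep(0)\to\p_th_0(0)$. Since $g_{-t}^{-1}=g_t+O(|t|^2)$, this limit is $\Delta_w\E_\C[F]=\langle T(w)F\rangle_\C$.

For several insertions, each $T_{\ep,\eta}(w_j)$ is a bounded variable supported near $w_j$. The innermost limit replaces one of them by $T^{f_j}(w_j)$, which is again an observable. We continue by induction.
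\end{proof}

\section{Discussion}\label{sdisc}

\subsection{Universality}

The variable $\bT$ depends on several choices, but by \eqref{ward} its correlations with distant observables do not. The central charge is not a matter of choice either. Let $Y$ and $Y'$ be square-integrable variables, supported in disjoint closed disks around $w$ and $w'$. Suppose that each satisfies the Ward identity on the plane for all test variables outside its disk. By density, each can be replaced by $T$ in turn, so
\[
\E_\C[YY']=\E_\C[T(w)Y']=\langle T(w)T(w')\rangle_\C=\frac{c/2}{(w-w')^4}.
\]
Any square-integrable local representation of the stress-energy tensor thus has the central charge \eqref{cc}.

\subsection{Some open questions}

We have avoided CLE on annuli rather than constructed it. For this reason, the hypotheses of \cite{D1} that concern annular domains are not proved here. Neither is the existence of the ellipse limit, or of the relative partition function of \cite{D1}, in a fixed region with a boundary. A natural route would be a version of Proposition \ref{propmulti} that holds uniformly under conditioning on a loop in a thin tube.

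Our estimates give smoothness, but not real analyticity, of CLE probabilities. It would also be interesting to insert $T$ next to renormalized fields of nonzero weight, and to extend the construction to Riemann surfaces.

\end{document}
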